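\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\mC}{\mathbb{C}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\Cl}{\mathrm{Cl}}

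\title{Scorza's theorem in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a general even spin curve of any genus $g\geq 3$ is determined by its Scorza quartic. The canonical curve is the only curve of points whose polar cubics are limits of sums of $g$ cubes, and the Scorza map is birational onto an irreducible component of the moduli space of quartics which possess such a curve. For $g=3$ this is Scorza's theorem of 1899. The generality assumption is explicit and cannot be dropped: in every composite genus there are non-trivial families of non-hyperelliptic spin curves with one and the same quartic. As an application, we recognize Jacobians, up to extra components, from the quartic term of a single theta function.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Polar cubics of a quartic}~

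All varieties in this paper are complex.

Let $V$ be a vector space of dimension $g$, with dual $\check V$, and let $\mP_*V$ be the space of lines in $V$. We identify a form on $V$ with the associated symmetric multilinear form. The first and second polars of a quartic $F\in S^4\check V$ are then
\[
P_aF=F(a,\cdot,\cdot,\cdot),\qquad P_{a,b}F=F(a,b,\cdot,\cdot)\qquad (a,b\in V).
\]
We study the points whose polar cubic is a sum of $g$ cubes.

\begin{defn}
A {\em Fermat cubic} is a form $l_1^3+\dots+l_g^3$, where $l_1,\dots,l_g$ is a basis of $\check V$. The Fermat cubics form one $\mathrm{GL}(V)$-orbit $\sF\subset S^3\check V$. The {\em Clebsch locus} of a quartic $F$ is
\[
\Cl(F):=\{[a]\in \mP_*V\mid P_aF\in \overline{\sF}\},
\]
with the scheme structure pulled back from $\overline{\sF}$.
\end{defn}

The codimension of $\sF$ is $\binom g3$. For $g=3$, $\overline\sF$ is defined by the Aronhold invariant and $\Cl(F)$ is the Clebsch covariant of $F$. For $g\geq 4$ the expected dimension of $\Cl(F)$ is negative.

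\subsection{Scorza's contribution}~

By a {\em spin curve} we mean a pair $(C,\theta)$ of a smooth projective curve of genus $g$ and a theta characteristic with $h^0(\theta)=0$. Such pairs form a dense open subset of the irreducible moduli space $\sS_g^+$ of even spin curves \cite{Cor}. For $x\in C$ let $I(x)$ be the unique member of $|\theta+x|$. These divisors are the fibers of the {\em theta-correspondence} $I\subset C\times C$. It is symmetric, has degree $g$ over each factor, and misses the diagonal.

\begin{thm}[Scorza \cite{Sc1}; see {\cite[Theorem 7.8]{DK}}]\label{thm:Scorza}
The Clebsch locus of a general ternary quartic is a smooth plane quartic with a natural non-effective theta characteristic. This defines a birational map from the moduli space of plane quartics to $\sS_3^+$.
\end{thm}

This theorem underlies Mukai's description of prime Fano threefolds of genus twelve as varieties of power sums \cite{Mu}.

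In \cite{Sc2} Scorza extended the inverse map to arbitrary genus. He attached to $(C,\theta)$ a quartic $F$ on $V=H^0(K_C)^\vee$ whose second polars $P_{x,y}F$, $(x,y)\in I$, are squares of linear forms. Dolgachev and Kanev \cite[\S 9]{DK} justified the construction under three assumptions and asked what these quartics are \cite[p.~218]{DK}. Takagi and Zucconi \cite{TZ} proved that the assumptions hold for a general spin curve. Farkas and Izadi \cite[Theorem 0.6]{FI} then showed that, up to a scalar,
\begin{equation}\label{eq:def}
F(u_1,u_2,u_3,u_4)=\partial_{u_1}\partial_{u_2}\partial_{u_3}\partial_{u_4}\log\vartheta(0),
\end{equation}
where $\vartheta$ is the theta function with the characteristic of $\theta$. We take (\ref{eq:def}) as the definition of the {\em Scorza quartic} of any spin curve. Recently Cottone and Russo proved that it varies algebraically and is smooth in general \cite[Proposition 1.5, Theorem A]{CR1}, and they computed it from $g$ fibers of $I$ \cite{CR2}.

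These results lead from the curve to the quartic. Theorem \ref{thm:Scorza} says more: the quartic determines the spin curve, and one knows which quartics occur. To our knowledge neither question has been answered for any $g\geq4$.

\subsection{Polygons and the main results}~

We regard $I$ as a graph with vertex set $C$.

\begin{defn}
An {\em inscribed $n$-gon} $(n\geq3)$ is a cyclic sequence of $n$ distinct points of $C$ in which consecutive points form a pair of $I$. A spin curve is {\em non-poristic} if $I$ is reduced and there are only finitely many inscribed triangles, quadrangles and pentagons.
\end{defn}

The name refers to Poncelet's porism. The condition can be tested at a single point of $C$, and for $g\geq3$ it implies that $C$ is not hyperelliptic (Lemma \ref{lem:open}). We then identify $C$ with its canonical image in $\mP_*V$.

\begin{thm}[see Proposition \ref{prop:exist} and Theorems \ref{thm:Cl}, \ref{thm:Torelli}]\label{thm:main1}
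Let $g\geq3$. The non-poristic spin curves form a dense Zariski open subset of $\sS_g^+$. Let $(C,\theta)$ be one of them and let $F$ be its Scorza quartic.
\begin{enumerate}[$(1)$]
\item $C$ is the only irreducible non-degenerate curve in $\Cl(F)$. If $I$ is irreducible, as it is in general, then $\Cl(F)$ is the union of $C$ and a finite set.
\item For a general $x\in C$ we have $P_xF=l_1^3+\dots+l_g^3$. The basis dual to $l_1,\dots,l_g$ consists of points $y_i$ of $C$, and $\theta\sim y_1+\dots+y_g-x$.
\item Every spin curve whose Scorza quartic is projectively equivalent to $F$ is isomorphic to $(C,\theta)$.
\end{enumerate}
\end{thm}

No generality is assumed for the second curve in (3). The next result describes the image of the Scorza map, and so gives an answer to the question of Dolgachev and Kanev.

\begin{thm}[=Corollary \ref{cor:birational}]\label{thm:main2}
For every $g\geq3$, the Scorza map is a birational map from $\sS_g^+$ onto an irreducible component of the moduli space of smooth quartics $\{F=0\}\subset\mP^{g-1}$ with $\dim\Cl(F)\geq1$.
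\end{thm}

For $g=3$ every quartic has $\dim\Cl(F)\geq1$, and we get Theorem \ref{thm:Scorza} back. In higher genus it is not enough to exclude hyperelliptic curves.

\begin{thm}[see Theorem \ref{thm:separated}]\label{thm:main3}
If $g$ is composite, then there are infinitely many pairwise non-isomorphic, non-hyperelliptic spin curves of genus $g$ with the same Scorza quartic.
\end{thm}

Here is the idea of Theorem \ref{thm:main1}. A point $a\in\mP_*V$ selects a subgraph of $I$ with at most $g(g-1)$ edges. If $a\in\Cl(F)$, then $P_aF$ makes $V$ into a commutative algebra in which the two ends of each edge multiply to zero. So their valencies add up to at least $g$. Unless $a\in C$, such a graph either contains a short polygon or has too many edges.

\subsection{Applications}~

The Scorza quartics of the $2^{g-1}(2^g+1)$ even theta characteristics of a general curve are pairwise inequivalent (Corollary \ref{cor:aut}), and the Scorza map is unramified at non-poristic curves (Corollary \ref{cor:inf}).

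Formula (\ref{eq:def}), applied to Riemann's theta function $\vartheta(z,\tau)$, defines a quartic $F_\tau$ for every $\tau$ in the Siegel space with $\vartheta(0,\tau)\neq0$. This gives a weak solution of the Schottky problem.

\begin{thm}[see Theorem \ref{thm:Schottky}]\label{thm:main4}
The period matrices of curves are dense in an irreducible component of the locus $\{\tau\mid \dim\Cl(F_\tau)\geq1\}$.
\end{thm}

As in the theorem of Andreotti and Mayer \cite{AM}, the proof identifies a conormal space with the space of quadrics through the canonical curve. For other weak solutions see \cite{FGSM} and its references. Fermat cubics of a different kind, coming from odd theta functions of Jacobians, were studied by McCrory, Shifrin and Varley \cite{MSV}.

\subsection{Final remarks}~

We do not know whether the finite set in Theorem \ref{thm:main1} (1) is empty for a general spin curve, and we do not classify all the spin curves for which (3) fails; see Problem \ref{prob}. The polar formulas in \ref{subsection:Szego} are known, and are proved here because we need them in a precise form.

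\section{The Clebsch locus of a Scorza quartic}~

In this section we prove Theorem \ref{thm:main1}. In \ref{subsection:Szego} we express the polars of $F$ through the Szeg\H{o} kernel. In \ref{subsection:exist} we construct non-poristic spin curves by induction on the genus. The central argument is in \ref{subsection:graph}, and we draw the conclusions in \ref{subsection:Torelli}.

\subsection{Review on the Szeg\H{o} kernel}\label{subsection:Szego}~

Let $(C,\theta)$ be a spin curve and $V=H^0(K_C)^\vee$. The {\em Szeg\H{o} kernel} is the meromorphic section
\[
S(x,y)=\frac{\vartheta(x-y)}{\vartheta(0)E(x,y)}
\]
of $\theta\boxtimes\theta$, where $E$ is the prime form \cite[Chapter II]{Fay}. It is antisymmetric and its zero divisor is $I$. Its only pole is the diagonal, along which it behaves like $1/(x-y)$.

\begin{nota}
At each point under consideration we choose a local coordinate $t$ and a square root of $dt$. Then $S(x,y)$ is a number, and $x\in C$ gives the vector $\omega\mapsto(\omega/dt)(x)$ of $V$, which we also denote by $x$. These vectors span $V$.
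\end{nota}

The following consequence of Fay's identity is familiar as the formula for the connected current correlators of free fermions.

\begin{lem}\label{lem:cyclic}
For $n\geq3$ distinct points $x_1,\dots,x_n$ of $C$,
\[
\partial_{x_1}\cdots\partial_{x_n}\log\vartheta(0)
=(-1)^{n-1}\sum S(x_{i_1},x_{i_2})S(x_{i_2},x_{i_3})\cdots S(x_{i_n},x_{i_1}),
\]
where the sum is over the $(n-1)!$ cyclic orderings of the points.
\end{lem}

\begin{proof}
Lift the points to the universal cover of $C$. For $e\in V$ near $0$, set $S_e(x,y):=\vartheta(e+x-y)/(\vartheta(e)E(x,y))$. We use two degenerate forms of Fay's identity \cite[Corollary 2.12, Proposition 2.10]{Fay}:
\begin{align*}
\partial_x\partial_y\log\vartheta(e)&=-S_e(x,y)S_e(y,x)-B(x,y),\\
\partial_zS_e(x,y)&=-S_e(x,z)S_e(z,y)-\bigl(r(x,z)-r(y,z)\bigr)S_e(x,y).
\end{align*}
Here the derivatives act on $e$, the term $B$ does not depend on $e$, and $r(x,z)=d_z\log E(x,z)$. Differentiate the first identity repeatedly by means of the second. The terms with $r$ cancel around each cycle, so $\partial_z$ inserts $z$ into each side of the cycle and changes the sign. Finally put $e=0$.
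\end{proof}

For $(x,y)\in I$ set
\[
h_{xy}(z):=S(x,z)S(z,y).
\]
This is a non-zero holomorphic differential, hence an element of $\check V$. It satisfies $h_{xy}=h_{yx}$ and
\begin{equation}\label{eq:face}
\mathrm{div}\,h_{xy}=(I(x)-y)+(I(y)-x).
\end{equation}

\begin{lem}[cf. {\cite[Proposition 1.2]{CR1}, \cite[Lemma 1.4]{CR2}}]\label{lem:polar}~
\begin{enumerate}[$(1)$]
\item $P_{x,y}F=-2h_{xy}^2$ for every $(x,y)\in I$.
\item $P_xF$ is a Fermat cubic if and only if $I(x)$ is reduced. In this case write $I(x)=y_1+\dots+y_g$ and $l_i:=h_{xy_i}$. Then $(y_i)$ and $(l_i)$ are dual bases up to scalars, and there are $c_i\neq0$ with
\begin{equation}\label{eq:Fermat}
P_xF=\sum_i c_il_i^3,\qquad P_{x,a}F=\sum_i c_il_i(a)\,l_i^2\quad(a\in V).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(1) Apply Lemma \ref{lem:cyclic} to $x,y$ and two general points $z,w$. Only the two cycles in which $x$ and $y$ are not consecutive contribute, and the product along each of them is $h_{xy}(z)h_{xy}(w)$.

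(2) If $I(x)$ is reduced, then by (\ref{eq:face}) $l_i(y_j)=0$ exactly when $i\neq j$. So (\ref{eq:Fermat}) follows from (1), with $c_i=-2/l_i(y_i)$.

Conversely, let $P_xF=\sum m_i^3$ be a Fermat cubic and let $y\in I(x)$. By (1), $\sum m_i(y)m_i^2=-2h_{xy}^2$. Hence exactly one $m_i(y)$ is non-zero, and $h_{xy}$ is proportional to this $m_i$. Thus $h_{xy}(y)\neq0$, and $y$ is a simple point of $I(x)$ by (\ref{eq:face}).
\end{proof}

\begin{lem}[cf. {\cite[Corollary 1.4]{CR1}}]\label{lem:unique}
Assume that $I$ is reduced. Let $H$ be a quartic such that $H(x,y,y',\cdot)=0$ for a general $x\in C$ and all distinct $y,y'\in I(x)$. Then $H\in\mC F$.
\end{lem}

\begin{proof}
For $x$ general and $y\in I(x)$, the kernel of $P_{x,y}H$ contains $I(x)-y$. So $P_{x,y}H=\lambda(x,y)P_{x,y}F$ for a scalar $\lambda(x,y)$. Evaluating at another such pair $(z,w)$, we get
\[
\bigl(\lambda(x,y)-\lambda(z,w)\bigr)h_{xy}(z)h_{xy}(w)=0.
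\]
For fixed $(x,y)$, the product $h_{xy}(z)h_{xy}(w)$ vanishes at only finitely many points of $I$. Hence $\lambda$ is constant. Since $I(x)$ spans $V$, we have $P_x(H-\lambda F)=0$ for general $x$, and so $H=\lambda F$.
\end{proof}

\subsection{Construction of non-poristic spin curves}\label{subsection:exist}~

\begin{defn}
A point $x\in C$ is {\em free} if $I(x)$ and all the $I(y)$, $y\in I(x)$, are reduced, and $x$ is not a vertex of an inscribed $n$-gon with $n\leq5$.
\end{defn}

When these divisors are reduced, $x$ is free if and only if the following holds.
\begin{enumerate}
\item[$(*)$] The $1+g+g(g-1)$ points $x$, $y\in I(x)$ and $z\in I(y)-x$ are distinct, and no two points $z$ coming from different points $y$ form a pair of $I$.
\end{enumerate}

\begin{lem}\label{lem:open}~
\begin{enumerate}[$(1)$]
\item A spin curve is non-poristic if and only if it has a free point. In this case all but finitely many points are free. The condition is Zariski open in moduli.
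\item A non-poristic spin curve of genus $g\geq3$ is not hyperelliptic.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The points in $(*)$ vary holomorphically with $(C,\theta,x)$. So in any algebraic family the set of free points is open in the classical topology. It is also constructible, hence Zariski open. All the assertions follow.

(2) Let $\iota$ be a hyperelliptic involution. Since $\theta$ is non-effective, $|\theta+g^1_2|$ is a base point free pencil of degree $g+1$. It contains $I(y)+\iota y$ for every $y$. If $y\neq y'$ lie in $I(x)$, then $I(y)+\iota y=I(y')+\iota y'$, because both divisors contain $x$. Thus $I(y)$ and $I(y')$ have a common part of degree $g-1\geq2$, and $x$ is not free.
\end{proof}

\begin{prop}\label{prop:exist}
Non-poristic spin curves exist in every genus $g\geq1$. Hence a general even spin curve is non-poristic.
\end{prop}

\begin{proof}
The second assertion follows from the first by Lemma \ref{lem:open} and the irreducibility of $\sS_g^+$. In genus one $I(x)$ is a single point, so there are no polygons. Let $g\geq2$ and let $(C,\theta)$ be non-poristic of genus $g-1$. We smooth one of Cornalba's spin curves \cite{Cor}; limits of theta-correspondences at the boundary are studied systematically in \cite{FV,FI}.

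\smallskip\noindent{\bf Step 1.} {\em A limit graph.}

For general $p,q\in C$, the function $f(x):=S(x,p)/S(x,q)$ has divisor $(I(p)+q)-(I(q)+p)$. So it is a map of degree $g$ from $C$ to $R:=\mP^1$. Define a graph on $C\sqcup R$ by giving the neighbors of each vertex:
\[
N(x):=I(x)+f(x)\quad(x\in C),\qquad N(t):=f^{-1}(t)\quad(t\in R).
\]
We claim that it has only finitely many polygons with at most five sides.

Those contained in $C$ are finite in number by assumption. Two points of $R$ are neither adjacent nor have a common neighbor. So any other such polygon has exactly one vertex in $R$. It therefore contains points $x\neq x'$ which are joined by a path of length at most three in $C$ and satisfy $f(x)=f(x')$.

The pairs joined by such a path lie on finitely many irreducible curves in $C\times C$, which do not depend on $p,q$. On each of these curves other than the diagonal, choose a point $(x,x')$ with $x\neq x'$. The function $S(x,\cdot)/S(x',\cdot)$ has a pole at $x$, so it is not constant. Thus $f(x)\neq f(x')$ for general $p,q$. Hence $f(x)=f(x')$ holds at only finitely many points of each curve, and the claim follows.

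\smallskip\noindent{\bf Step 2.} {\em Smoothing.}

Let $X=C\cup R$ be the nodal curve of arithmetic genus $g$ obtained by gluing $p$ to $0$ and $q$ to $\infty$. Take a smoothing $\sX\to\Delta$ over a disc, with smooth total space. The line bundle $\omega_{\sX/\Delta}(-R)$ restricts to $K_C$ on $C$ and to $\sO(2)$ on $R$. So $\theta$ and $\sO_R(1)$ can be glued to a square root $\sL_0$ of its restriction to $X$. After shrinking $\Delta$, $X$ is a deformation retract of $\sX$, and $\sL_0$ extends to a square root $\sL$ on $\sX$.

A section of $\sL_0$ vanishes on $C$, hence at two points of $R$, hence everywhere. So $h^0(\sL_0)=h^1(\sL_0)=0$, and $(X_\epsilon,\sL_\epsilon)$ is a spin curve of genus $g$ for small $\epsilon\neq0$. Let $I_\epsilon$ be its theta-correspondence.

\smallskip\noindent{\bf Step 3.} {\em For all but finitely many $v\in C\sqcup R$, the divisor $N(v)$ consists of $g$ distinct smooth points of $X$, and $I_\epsilon(v_\epsilon)\to N(v)$ whenever $v_\epsilon\in X_\epsilon$ tends to $v$.}

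Let $x\in C$ be general. Up to a scalar, the only section of $\sL_0(x)$ is $S(x,\cdot)$ on $C$, extended to $R$ by the linear form with the prescribed values at the two nodes. After rescaling the coordinate of $R$, its zero divisor is $I(x)+f(x)$. Since $h^0(\sL_0(x))=1$ and $h^1(\sL_0(x))=0$, this divisor moves holomorphically when $x$ moves in $\sX$. This proves the assertion for $x$. It also shows that, near $x$, the map $f$ deforms to a holomorphic map $f_\epsilon$ with $f_\epsilon(x_\epsilon)\in I_\epsilon(x_\epsilon)$.

Now let $t\in R$ be general and let $t_\epsilon\to t$. The map $f$ is \'etale at each of the $g$ points $x\in f^{-1}(t)$. So there are points $x_\epsilon\to x$ with $f_\epsilon(x_\epsilon)=t_\epsilon$. By the symmetry of $I_\epsilon$, these $g$ points lie in $I_\epsilon(t_\epsilon)$, and they exhaust it.

\smallskip
Finally, choose $x\in C$ which lies on no polygon of Step 1, and such that Step 3 applies to every vertex at distance at most two from $x$. This excludes only finitely many points. The analogue of $(*)$ holds for $x$ in the limit graph. By Step 3, every $x_\epsilon$ close to $x$ is a free point of $X_\epsilon$.
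\end{proof}

\begin{rem}
For a general spin curve, $I$ is smooth by \cite[Theorem 4.1]{FV}. It is also connected, being nef with $I^2=2g(g-1)>0$. So it is irreducible.
\end{rem}

\subsection{The graph attached to a point}\label{subsection:graph}~

We first record a property of limits of Fermat cubics. It rests on Strassen's commutation equations \cite{St}.

\begin{lem}\label{lem:algebra}
Let $T\in\overline{\sF}$, and assume that $T(e,\cdot,\cdot)$ is non-degenerate for some $e\in V$. For $u\in V$ let $\Lambda(u)$ be the kernel of $T(u,\cdot,\cdot)$, and let $k(u):=\dim\Lambda(u)$. If $v\in\Lambda(u)$, then
\[
k(u)+k(v)\geq g.
\]
If equality holds, then $\Lambda(v)\subset\Lambda(v')$ for every $v'\in\Lambda(u)$.
\end{lem}

\begin{proof}
Define a commutative product on $V$ by $T(u*v,e,\cdot)=T(u,v,\cdot)$. If $T=\sum l_i^3$, then $l_i(u*v)=l_i(u)l_i(v)/l_i(e)$, so the product is associative. By continuity it is associative for our $T$.

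Now $\Lambda(u)$ is the annihilator of $u$. So it contains the ideal $v*V$, which has dimension $g-k(v)$. In the case of equality, every $v'\in\Lambda(u)$ is a multiple of $v$.
\end{proof}

For the rest of this subsection, $(C,\theta)$ is non-poristic and $g\geq3$.

\begin{nota}
Let $\widetilde I$ be the normalization of $I$. For $a\in V$, the formula $\sigma_a(x,y):=h_{xy}(a)$ defines a holomorphic section of $M:=(\theta\boxtimes\theta)|_{\widetilde I}$. The sections $\sigma_a$ have no common zero, since $h_{xy}\neq0$. The degree of $M$ is positive on each component, and its total degree is $2g(g-1)$.

Let $G_a$ be the graph whose edges are the pairs $\{x,y\}$ with $(x,y)\in I$ and $h_{xy}(a)=0$. Its vertices are the ends of these edges.
\end{nota}

If $\sigma_a$ has only finitely many zeros, then
\begin{equation}\label{eq:edges}
G_a \text{ has at most } g(g-1) \text{ edges},
\end{equation}
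because each edge gives two zeros $(x,y)$ and $(y,x)$.

\begin{prop}\label{prop:key}
Let $[a]\in\Cl(F)\setminus C$, and assume that $\sigma_a$ has only finitely many zeros. Then every connected component of $G_a$ contains a point which is not free.
\end{prop}

\begin{proof}
Set $T:=P_aF$. By (\ref{eq:Fermat}), $T(x,\cdot,\cdot)$ is non-degenerate for a general $x\in C$. So Lemma \ref{lem:algebra} applies, and we use its notation.

Suppose that all the vertices of a component $\Gamma$ are free. For $x\in\Gamma$, (\ref{eq:Fermat}) shows that the neighbors of $x$ in $\Gamma$ form a basis of $\Lambda(x)$. Thus $k(x)$ is the valency of $x$.

\smallskip\noindent{\bf Step 1.} {\em $2\leq k(x)\leq g-2$ for every $x\in\Gamma$.}

If $k(x)\geq g-1$, then all but at most one of the $l_i(a)$ vanish. So $[a]$ is a point of $I(x)$, against $[a]\notin C$. This gives the upper bound. The lower bound follows by applying Lemma \ref{lem:algebra} to an edge at $x$.

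\smallskip\noindent{\bf Step 2.} {\em $k(x)+k(y)\geq g+1$ for every edge $\{x,y\}$ of $\Gamma$.}

Otherwise $k(x)+k(y)=g$. By Step 1 we can choose
\begin{itemize}
\item a neighbor $y'\neq y$ of $x$ in $\Gamma$,
\item a neighbor $w\neq x$ of $y$ in $\Gamma$, and
\item a point $z\in I(y')$ which is not a neighbor of $y'$ in $\Gamma$; in particular $z\neq x$.
\end{itemize}
By Lemma \ref{lem:algebra}, $w\in\Lambda(y)\subset\Lambda(y')$. The form $h_{y'z}$ vanishes on $I(y')-z$, hence on $\Lambda(y')$, hence at $w$. By (\ref{eq:face}), $w\in I(y')$ or $w\in I(z)$. Both contradict $(*)$ for $x$.

\smallskip\noindent{\bf Step 3.} {\em Counting the edges.}

By Steps 1 and 2, all valencies in $\Gamma$ lie between $3$ and $g-2$. So $g\geq5$. For $3\leq k\leq g-2$, concavity in $k$ gives
\[
(k-1)(g+1-k)\geq\min\{2(g-2),\,3(g-3)\}=2(g-2).
\]
By Step 2 there is a vertex $p$ with $k(p)\geq(g+1)/2$. Consider the paths $p,w,y$ in $\Gamma$ with $y\neq p$. Since $\Gamma$ contains no polygon with at most five sides, their ends $y$ are distinct, and no end is adjacent to $p$ or to another end. So the edges at $p$ and the edges at the various $y$ are all different. Also $k(y)\geq g+1-k(w)$ by Step 2. Summing over the neighbors $w$ of $p$, the number of edges of $\Gamma$ is at least
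\[
k(p)+\sum_w\bigl(k(w)-1\bigr)\bigl(g+1-k(w)\bigr)
\geq\frac{g+1}2(2g-3)=g(g-1)+\frac{g-3}2.
\]
This contradicts (\ref{eq:edges}).
\end{proof}

\subsection{Recovering the spin curve}\label{subsection:Torelli}~

\begin{lem}\label{lem:contain}
For every spin curve, the image of the canonical map lies in $\Cl(F)$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:exist}, every triple $(C,\theta,x)$ is a limit of triples with $I(x)$ reduced. For these $P_xF\in\sF$ by Lemma \ref{lem:polar}. The quartic (\ref{eq:def}) depends continuously on the spin curve.
\end{proof}

\begin{thm}\label{thm:Cl}
Let $(C,\theta)$ be non-poristic of genus $g\geq3$. Then $\Cl(F)\setminus C$ is contained in a finite union of proper linear subspaces. It is finite if $I$ is irreducible.
\end{thm}

\begin{proof}
For each component $I_\alpha$ of $\widetilde I$, let $\sigma^\alpha\colon V\to H^0(I_\alpha,M)$ be the map $a\mapsto\sigma_a|_{I_\alpha}$. Its image is base point free and $M$ has positive degree, so its rank is at least two. The points $a$ for which $\sigma_a$ has infinitely many zeros lie in the proper subspaces $\ker\sigma^\alpha$.

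Let $[a]$ be any other point of $\Cl(F)\setminus C$. Let $\Sigma$ be the set of points of $C$ at distance at most $g(g-1)$, in the graph $I$, from a point which is not free. It is finite and does not depend on $a$. By Proposition \ref{prop:key} and (\ref{eq:edges}), all the vertices of $G_a$ lie in $\Sigma$. So there are only finitely many possibilities for the zero divisor of $\sigma^\alpha(a)$. Hence $\sigma^\alpha(a)$ lies on one of finitely many lines, and the inverse image of each line is a proper subspace of $V$.

The forms $h_{xy}$ span $\check V$. So if $I$ is irreducible, then $\sigma^\alpha$ is injective, and all our subspaces have dimension at most one.
\end{proof}

Together with Lemmas \ref{lem:contain} and \ref{lem:polar}, this proves (1) and (2) of Theorem \ref{thm:main1}.

\begin{thm}\label{thm:Torelli}
Let $(C,\theta)$ be non-poristic of genus $g\geq3$, and let $(C',\theta')$ be any spin curve of genus $g$. Every projective equivalence between their Scorza quartics is induced by an isomorphism $C'\to C$ which carries $\theta'$ to $\theta$.
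\end{thm}

\begin{proof}
Identify the two canonical spaces by the given equivalence, so that the two quartics are proportional. By Lemma \ref{lem:contain}, the canonical image of $C'$ is an irreducible non-degenerate curve in $\Cl(F)$. By Theorem \ref{thm:Cl} it is $C$. Since $C$ is not rational, $C'$ is not hyperelliptic, and the equivalence restricts to an isomorphism $C'\to C$.

Let $x$ be a free point of $C$. Then $P_xF$ is a Fermat cubic. By Lemma \ref{lem:polar} (2) for both spin curves, $I(x)$ and $I'(x)$ are reduced and both equal the set of $y\in\mP_*V$ with $\mathrm{rank}\,P_{x,y}F=1$. Hence $\theta'+x\sim\theta+x$.
\end{proof}

\begin{cor}\label{cor:aut}
For a non-poristic spin curve of genus $g\geq3$, the projective automorphism group of $F$ is $\mathrm{Aut}(C,\theta)$. The Scorza quartics of the even theta characteristics of a general curve of genus $g\geq3$ are pairwise projectively inequivalent.
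\end{cor}

\begin{proof}
The first assertion follows from Theorem \ref{thm:Torelli}, since $F$ is intrinsic. For the second, $\sS_g^+$ is finite over the moduli space of curves. So all the even theta characteristics of a general curve are non-poristic, and such a curve has no non-trivial automorphism.
\end{proof}

\section{The image and the fibers of the Scorza map}~

In \ref{subsection:tangent} we compute the tangent space of the Clebsch locus. We use it to prove Theorem \ref{thm:main2} in \ref{subsection:image} and Theorem \ref{thm:main4} in \ref{subsection:Schottky}. The examples of Theorem \ref{thm:main3} are in \ref{subsection:separated}. We assume $g\geq3$ throughout.

\subsection{Tangent space of the Clebsch locus}\label{subsection:tangent}~

Let $x$ be a free point of $(C,\theta)$, and let $y_i$, $l_i$ be as in Lemma \ref{lem:polar}. The tangent space of the orbit $\sF$ at $P_xF$ is $\sum l_i^2\,\check V$. In other words,
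\begin{equation}\label{eq:TF}
T_{P_xF}\sF=\{T\in S^3\check V\mid T(y_i,y_j,y_k)=0\text{ for all distinct }i,j,k\}.
\end{equation}

\begin{nota}
Set $s_{ij}:=S(y_i,y_j)$ for $i\neq j$. It is non-zero because $x$ lies on no triangle. Set $\beta_{ij}:=l_il_j/s_{ij}=-\beta_{ji}\in S^2\check V$. For distinct $i,j,k$ set
\[
q_{ijk}:=\sum s_{ij}s_{jk}\,l_il_k=2s_{ij}s_{jk}s_{ki}(\beta_{ij}+\beta_{jk}+\beta_{ki}),
\]
where the sum is over the six permutations of $i,j,k$. Let $W$ be the span of the $q_{ijk}$, and let $\sQ\subset S^2\check V$ be the space of quadrics containing $C$. Let $G\in S^6\check V$ be the sixth derivative of $\log\vartheta$ at $0$.
\end{nota}

\begin{lem}\label{lem:Petri}
The map $\rho(q):=q|_C/S(x,\cdot)^2$ gives an exact sequence
\[
0\to\sQ\to W\xrightarrow{\ \rho\ }H^0(K_C-2x)\to0.
\]
Moreover, for distinct $i,j,k$,
\begin{equation}\label{eq:FG}
F(\cdot,y_i,y_j,y_k)=\rho(q_{ijk}),\qquad G(x,y_i,y_j,y_k,\cdot,\cdot)=-2q_{ijk}.
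\end{equation}
\end{lem}

\begin{proof}
Let $z,w\in C$ be general. By Lemma \ref{lem:cyclic}, with the sum over six permutations,
\[
F(z,y_i,y_j,y_k)=\sum s_{ij}s_{jk}S(z,y_i)S(z,y_k)=q_{ijk}(z,z)/S(x,z)^2.
\]
In $G(x,y_i,y_j,y_k,z,w)$ only the cycles in which $x$ lies between $z$ and $w$ contribute. The cycle $x,z,y_i,y_j,y_k,w$ gives $s_{ij}s_{jk}\,l_i(z)l_k(w)$, and the others arise by permuting $i,j,k$ and exchanging $z,w$. This proves (\ref{eq:FG}). In particular $\rho(W)$ consists of holomorphic differentials. They vanish doubly at $x$, where $S(x,\cdot)^2$ has a double pole.

The $\beta_{ij}$ with $i<j$ are linearly independent, and the cycle space of a complete graph is spanned by its triangles. Therefore
\[
W=\Bigl\{\sum_{i<j}c_{ij}\beta_{ij}\Bigm| c_{ji}=-c_{ij},\ \sum_jc_{ij}=0\text{ for all }i\Bigr\},\qquad\dim W=\binom{g-1}2.
\]
A quadric $q\in\sQ$ vanishes at the points $y_i$, so $q=\sum_{i<j}c_{ij}\beta_{ij}$ for some skew matrix $(c_{ij})$. On $C$ we have
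\[
\beta_{ij}(z,z)/S(x,z)^2=S(z,y_i)S(z,y_j)/s_{ij}.
\]
This differential has residues $1$ at $y_i$ and $-1$ at $y_j$, and no other pole. So $q|_C=0$ implies $\sum_jc_{ij}=0$, that is, $q\in W$. Thus $\ker\rho=\sQ$.

By Max Noether's theorem, $\dim\sQ=\binom{g-2}2$. Hence $\rho$ has rank $g-2=h^0(K_C-2x)$.
\end{proof}

\begin{prop}\label{prop:smooth}
The scheme $\Cl(F)$ is a smooth curve at every free point of $C$.
\end{prop}

\begin{proof}
By (\ref{eq:TF}), a vector $v\in V$ is tangent to the cone over $\Cl(F)$ at $x$ if and only if all the $F(v,y_i,y_j,y_k)$ vanish. By Lemma \ref{lem:Petri}, this means that $v$ annihilates $H^0(K_C-2x)$. So $[v]$ lies on the tangent line of $C$.
\end{proof}

\subsection{Which quartics are Scorza quartics}\label{subsection:image}~

Fix $V$. Let $\sN\subset S^4\check V$ be the closed set of quartics with $\dim\Cl(F)\geq1$. Let $\sR$ be the closure of the set of all Scorza quartics of genus $g$, transported to $V$ by arbitrary linear isomorphisms. It is irreducible, and $\sR\subset\sN$ by Lemma \ref{lem:contain}.

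\begin{lem}\label{lem:pairs}
Let $Z(F)\subset\mP_*V\times\mP_*V$ be the scheme of pairs $(a,b)$ with $\mathrm{rank}\,P_{a,b}F\leq1$, defined by the $2\times2$ minors. If $x$ is free and $y\in I(x)$, then the Zariski tangent space of $Z(F)$ at $(x,y)$ has dimension at most one.
\end{lem}

\begin{proof}
Let $\Pi:=\ker h_{xy}\subset V$. It has the two bases $I(x)-y$ and $I(y)-x$. A pair $(u,v)\in V/\mC x\oplus V/\mC y$ is tangent to $Z(F)$ if and only if
\[
q:=P_{x,v}F|_\Pi=-P_{u,y}F|_\Pi.
\]
By (\ref{eq:Fermat}) for $x$ and for $y$, the form $q$ is diagonal in both bases and determines $(u,v)$.

Fix $z\in I(x)-y$. Its coordinates in the second basis are non-zero multiples of the $h_{yw}(z)$, $w\in I(y)-x$. By (\ref{eq:face}) none of them vanishes, because $x$ lies on no triangle and on no quadrangle. If $q(z,z)=0$, then $z\in\ker q$, by diagonality in the first basis. Diagonality in the second basis then forces $q=0$. So $(u,v)$ is determined by the number $q(z,z)$.
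\end{proof}

\begin{thm}\label{thm:component}
Let $(C,\theta)$ be non-poristic with $I$ irreducible. Then $\sR$ is the only irreducible component of $\sN$ through its Scorza quartic $F$.
\end{thm}

\begin{proof}
Let $(\Delta,0)$ be a smooth irreducible pointed algebraic curve, and let $\epsilon\mapsto F_\epsilon$ be a morphism $\Delta\to\sN$ with $F_0=F$. It suffices to show that $F_\epsilon\in\sR$ for $\epsilon$ near $0$. We shrink $\Delta$ whenever necessary.

\smallskip\noindent{\bf Step 1.} {\em There is a smooth family of canonical curves $C_\epsilon\subset\Cl(F_\epsilon)$ with $C_0=C$.}

By Theorem \ref{thm:Cl} and semicontinuity, every $\Cl(F_\epsilon)$ has dimension one. Let $\sB\subset\mP_*V\times\Delta$ be a two-dimensional irreducible component of their union, with reduced structure. It is flat and proper over $\Delta$. So its fiber over $0$ is purely one-dimensional, and is therefore supported on $C$. By Proposition \ref{prop:smooth}, $\sB\to\Delta$ is smooth at the free points of $C$.

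The fiber over $0$ of the normalization of $\sB$ has no embedded points, is finite over $C$, and is isomorphic to $C$ over the free points. Since $C$ is smooth, this fiber is isomorphic to $C$. Hence the normalization is smooth over $\Delta$ and embeds in $\mP_*V\times\Delta$, so it equals $\sB$. Its fibers $C_\epsilon$ are non-degenerate curves of genus $g$ and degree $2g-2$, hence canonical.

\smallskip\noindent{\bf Step 2.} {\em $I$ deforms to a symmetric correspondence on $C_\epsilon$.}

Let $\sB^\circ\subset\sB$ be the open set of $(a,\epsilon)$ with $P_aF_\epsilon\in\sF$. For such a point there are exactly $g$ points $b$ with $(a,b)\in Z(F_\epsilon)$, namely those of the basis dual to the linear forms of the Fermat cubic. They form a finite \'etale cover $\sJ^\circ\to\sB^\circ$. By Lemma \ref{lem:polar}, the part of $\sJ^\circ$ over $0$ is an open subset of the irreducible curve $I$. Every connected component of $\sJ^\circ$ meets this part, so the smooth surface $\sJ^\circ$ is irreducible. Let $\sJ$ be its closure in the total space $\sZ$ of the family $Z(F_\epsilon)$.

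Let $x$ be free and $y\in I(x)$. By Lemma \ref{lem:pairs}, the tangent space of $\sZ$ at $(x,y,0)$ has dimension at most two. So $\sJ$ is the only irreducible surface in $\sZ$ through this point. The transpose of $\sJ$ also lies in $\sZ$ and passes through $(x,y,0)$. Hence $\sJ$ is symmetric.

In particular $\sJ$ is a divisor in the smooth threefold $\sB\times_\Delta\sB$, of degree $g$ over each factor. Its fiber $J_0$ contains $I$ and has the same degrees on the two rulings of $C\times C$. So $J_0=I$.

\smallskip\noindent{\bf Step 3.} {\em $F_\epsilon$ is a Scorza quartic.}

For $\epsilon$ near $0$, the fiber $J_\epsilon$ misses the diagonal $\delta$ of $C_\epsilon\times C_\epsilon$. The cohomology class of $J_\epsilon-\delta$ is a combination of the two rulings, because this holds for $\epsilon=0$. Since $J_\epsilon$ is symmetric, it follows that $\sO(J_\epsilon-\delta)\simeq\theta_\epsilon\boxtimes\theta_\epsilon$ for a line bundle $\theta_\epsilon$. Restricting to $\delta$ gives $2\theta_\epsilon\sim K_{C_\epsilon}$.

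For a general $x\in C_\epsilon$, the divisor $J_\epsilon(x)\in|\theta_\epsilon+x|$ consists of $g$ points which form a basis of $V$. So $h^0(\theta_\epsilon+x)=1$ by the Riemann--Roch theorem. Since $x\notin J_\epsilon(x)$, we get $h^0(\theta_\epsilon)=0$. Thus $J_\epsilon$ is the theta-correspondence of the spin curve $(C_\epsilon,\theta_\epsilon)$, and it is reduced. By construction $F_\epsilon(x,y,y',\cdot)=0$ for distinct $y,y'\in J_\epsilon(x)$. Lemma \ref{lem:unique} gives $F_\epsilon\in\sR$.
\end{proof}

\begin{cor}\label{cor:birational}
The Scorza map is a birational map from $\sS_g^+$ onto an irreducible component of the moduli space of smooth quartics with $\dim\Cl(F)\geq1$.
\end{cor}

\begin{proof}
By \cite[Proposition 1.5, Theorem A]{CR1}, the Scorza map is a rational map from $\sS_g^+$ to the moduli space of smooth quartics. It is injective on a dense open set by Proposition \ref{prop:exist} and Theorem \ref{thm:Torelli}, hence birational onto the closure of its image. By Theorem \ref{thm:component}, this closure is a component of the stated locus.
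\end{proof}

\subsection{Relation with the Schottky problem}\label{subsection:Schottky}~

Let $(C,\theta)$ be non-poristic. Choose a symplectic basis of $H_1(C,\mathbb Z)$ in which $\theta$ has characteristic zero, and let $\tau_0$ be the period matrix. Then $V=\mC^g$, $F=F_{\tau_0}$, and the tangent space of the Siegel space is $S^2V$. By the local Torelli theorem, the period matrices of the small deformations of $C$ form a manifold $\sP$ of dimension $3g-3$, with tangent space $\sQ^\perp$ at $\tau_0$.

Consider the analytic space $\sW:=\{(\tau,a)\mid a\in\Cl(F_\tau)\}$. By Lemma \ref{lem:contain}, it contains the universal canonical curve over $\sP$.

\begin{prop}\label{prop:incidence}
If $x\in C$ is free, then near $(\tau_0,x)$ the space $\sW$ is smooth and coincides with the universal canonical curve over $\sP$.
\end{prop}

\begin{proof}
It suffices to show that the tangent space of $\sW$ has dimension at most $3g-2$. Set $L:=\log\vartheta$. By the heat equation, the derivative of $L$ with respect to $\tau$ in the direction $Q\in S^2V$ is
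\[
\frac1{4\pi\sqrt{-1}}\sum_{j,k}Q_{jk}\bigl(\partial_j\partial_kL+\partial_jL\,\partial_kL\bigr).
\]
Since $L$ is even, the terms of degree four give
\[
\dot F=\frac1{4\pi\sqrt{-1}}\,G(Q,\cdot,\cdot,\cdot,\cdot)+X\cdot F.
\]
Here $X\in\mathrm{End}\,V$ depends linearly on $Q$ and acts on forms as a derivation. By (\ref{eq:Fermat}), $F(x,y_i,y_j,\cdot)=0$ for $i\neq j$. Hence
\begin{equation}\label{eq:X}
(X\cdot F)(x,y_i,y_j,y_k)=F(Xx,y_i,y_j,y_k)
\end{equation}
for distinct $i,j,k$. By (\ref{eq:TF}) and (\ref{eq:FG}), a pair $(Q,v)$ with $v\in V/\mC x$ is tangent to $\sW$ if and only if
\[
\rho(q)(v+Xx)=\frac1{2\pi\sqrt{-1}}\langle Q,q\rangle\qquad\text{for all }q\in W.
\]
Now use Lemma \ref{lem:Petri}. Taking $q\in\sQ$ gives $Q\in\sQ^\perp$. Given $Q$, the vector $v$ is determined modulo the tangent direction of $C$.
\end{proof}

\begin{thm}\label{thm:Schottky}
Assume moreover that $I$ is irreducible. Then a matrix $\tau$ close to $\tau_0$ is the period matrix of a curve if and only if $\dim\Cl(F_\tau)\geq1$, and in this case $\tau\in\sP$.
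\end{thm}

\begin{proof}
A period matrix has $\dim\Cl(F_\tau)\geq1$ by Lemma \ref{lem:contain}. Conversely, let $\tau_n\to\tau_0$ with $\dim\Cl(F_{\tau_n})\geq1$. By Theorem \ref{thm:Cl}, there is a hyperplane which meets $\Cl(F)$ only in free points of $C$. It meets $\Cl(F_{\tau_n})$ in some point $a_n$. Every limit point of $(a_n)$ is a free point of $C$. So $\tau_n\in\sP$ for large $n$, by Proposition \ref{prop:incidence}.
\end{proof}

Theorem \ref{thm:main4} follows, because Teichm\"uller space is connected.

\begin{cor}\label{cor:inf}
Let $(C,\theta)$ be non-poristic. If the derivative $\dot F$ of $F_\tau$ at $\tau_0$ in a direction $Q\in S^2V$ lies in $\mathrm{End}\,V\cdot F$, then $Q=0$. In particular the Scorza map is unramified at $(C,\theta)$.
\end{cor}

\begin{proof}
Let $\dot F=Y\cdot F$. By (\ref{eq:TF}) and (\ref{eq:X}), the pair $(Q,-Yx)$ is tangent to $\sW$ at $(\tau_0,x)$ for every free $x$. By Proposition \ref{prop:incidence}, $Q$ is tangent to $\sP$. Moreover, the normal field of the corresponding first order deformation of the canonical curve agrees with the one induced by $-Y$, at all free points and hence everywhere. So this deformation is trivial, and $Q=0$.
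\end{proof}

\subsection{Curves with separated variables}\label{subsection:separated}~

Fix $m,n\geq3$ and set $g:=(m-1)(n-1)$. Every composite number has this form. Let $\varphi,\psi\colon\mP^1\to\mP^1$ be simply branched maps of degrees $m$ and $n$. For $\gamma\in\mathrm{PGL}_2$ set
\[
C_\gamma:=\{(u,v)\mid\varphi(u)=\gamma\psi(v)\}\subset\mP^1\times\mP^1,\qquad
\theta_\gamma:=\sO_{C_\gamma}(m-1,-1).
\]
The curve $C_\gamma$ has bidegree $(m,n)$. It is smooth, of genus $g$, when $\gamma$ carries no branch point of $\psi$ to a branch point of $\varphi$. Its canonical system is cut out by the very ample system $|\sO(m-2,n-2)|$. So it is not hyperelliptic, and $\check V=H^0(\mP^1\times\mP^1,\sO(m-2,n-2))$ does not depend on $\gamma$.

\begin{thm}\label{thm:separated}
Whenever $C_\gamma$ is smooth, $(C_\gamma,\theta_\gamma)$ is a spin curve, and its Scorza quartic does not depend on $\gamma$ up to a scalar. The curves $C_\gamma$ vary in moduli.
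\end{thm}

\begin{proof}
On $C_\gamma$ we have $\sO(m,0)\simeq\sO(0,n)$. Hence $2\theta_\gamma\sim K_{C_\gamma}$. The first two terms of
\[
0\to\sO(-1,-1-n)\to\sO(m-1,-1)\to\theta_\gamma\to0
\]
have no cohomology, so $\theta_\gamma$ is non-effective.

Let $x=(u,v)\in C_\gamma$ be general. The grid $\varphi^{-1}\varphi(u)\times\psi^{-1}\psi(v)$ is a divisor on $C_\gamma$ of class $\sO(m,0)$. Subtract its row and its column through $x$, and add $x$. The result is an effective divisor in $|\theta_\gamma+x|$. Therefore
\[
I(x)=\{(u',v')\mid\varphi(u')=\varphi(u),\ \psi(v')=\psi(v),\ u'\neq u,\ v'\neq v\},
\]
and this divisor is reduced.

Write $\varphi=f_0/f_1$ with coprime polynomials, and set
\[
H_\varphi(u_1,\dots,u_4):=
\frac{\det\bigl(f_0(u_i),\ f_1(u_i),\ u_if_0(u_i),\ u_if_1(u_i)\bigr)_{1\leq i\leq4}}{\prod_{i<j}(u_i-u_j)}.
\]
This is a symmetric polynomial of degree at most $m-2$ in each variable. It is non-zero because $f_0,f_1,uf_0,uf_1$ are linearly independent. It vanishes when $u_1,u_2,u_3$ are distinct points of one fiber of $\varphi$, because the first three rows then lie in a plane.

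Define $H_\psi(v_1,\dots,v_4)$ in the same way. The product $H:=H_\varphi H_\psi$ is a non-zero element of $S^4\check V$ which does not depend on $\gamma$. Two distinct points $y,y'$ of $I(x)$ differ in at least one coordinate, so $H(x,y,y',\cdot)=0$. By Lemma \ref{lem:unique}, $H$ is the Scorza quartic of $(C_\gamma,\theta_\gamma)$ up to a scalar.

Finally, choose $\gamma$ which carries exactly one branch point of $\psi$ to a branch point of $\varphi$. Then $C_\gamma$ has a single singular point, which is a node. It is irreducible, because the two parts of a reducible curve of bidegree $(m,n)$ have intersection number at least $\min\{m,n\}\geq3$. So our family degenerates to a singular stable curve, and its moduli map is not constant.
\end{proof}

In these examples every point lies on an inscribed triangle, and $\Cl(F)$ contains the surface $\mP^1\times\mP^1$. They suggest the first of the following questions.

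\begin{prob}\label{prob}~
\begin{enumerate}[(1)]
\item Are the curves of Theorem \ref{thm:separated}, with $\varphi$ and $\psi$ allowed to have arbitrary branching, the only non-hyperelliptic spin curves which are not determined by their Scorza quartics?
\item Is $\Cl(F)=C$ for a general spin curve of genus $g\geq4$?
\end{enumerate}
\end{prob}

\begin{thebibliography}{FGSM21}

\bibitem[AM67]{AM}
A.~Andreotti and A.~L.~Mayer, \emph{On period relations for abelian integrals on algebraic curves}, Ann. Scuola Norm. Sup. Pisa (3) \textbf{21} (1967), 189--238.

\bibitem[Cor89]{Cor}
M.~Cornalba, \emph{Moduli of curves and theta-characteristics}, Lectures on Riemann surfaces (Trieste, 1987), World Scientific, 1989, pp.~560--589.

\bibitem[CR26a]{CR1}
M.~G.~Cottone and F.~Russo, \emph{Smooth and singular Scorza quartics}, arXiv:2612.32319.

\bibitem[CR26b]{CR2}
M.~G.~Cottone and F.~Russo, \emph{Explicit Scorza quartics}, arXiv:2612.32337.

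\bibitem[DK93]{DK}
I.~Dolgachev and V.~Kanev, \emph{Polar covariants of plane cubics and quartics}, Adv. Math. \textbf{98} (1993), 216--301.

\bibitem[Fay73]{Fay}
J.~D.~Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math., vol. 352, Springer, 1973.

\bibitem[FGSM21]{FGSM}
H.~M.~Farkas, S.~Grushevsky and R.~Salvati Manni, \emph{An explicit solution to the weak Schottky problem}, Algebr. Geom. \textbf{8} (2021); arXiv:1710.02938.

\bibitem[FI24]{FI}
G.~Farkas and E.~Izadi, \emph{Szeg\H{o} kernels and Scorza quartics on the moduli space of spin curves}, arXiv:2409.13303.

\bibitem[FV14]{FV}
G.~Farkas and A.~Verra, \emph{The geometry of the moduli space of odd spin curves}, Ann. of Math. (2) \textbf{180} (2014), 927--970.

\bibitem[MSV94]{MSV}
C.~McCrory, T.~Shifrin and R.~Varley, \emph{Siegel modular forms generated by invariants of cubic hypersurfaces}, arXiv:alg-geom/9403005.

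\bibitem[Muk04]{Mu}
S.~Mukai, \emph{Plane quartics and Fano threefolds of genus twelve}, The Fano Conference, Univ. Torino, 2004, pp.~563--572.

\bibitem[Sco99]{Sc1}
G.~Scorza, \emph{Un nuovo teorema sopra le quartiche piane generali}, Math. Ann. \textbf{52} (1899), 457--461.

\bibitem[Sco00]{Sc2}
G.~Scorza, \emph{Sopra le curve canoniche di uno spazio lineare qualunque e sopra certi loro covarianti quartici}, Atti Accad. Reale Sci. Torino \textbf{35} (1900), 765--773.

\bibitem[Str83]{St}
V.~Strassen, \emph{Rank and optimal computation of generic tensors}, Linear Algebra Appl. \textbf{52/53} (1983), 645--685.

\bibitem[TZ08]{TZ}
H.~Takagi and F.~Zucconi, \emph{Scorza quartics of trigonal spin curves and their varieties of power sums}, arXiv:0801.1760; see also \emph{Spin curves and Scorza quartics}, Math. Ann. \textbf{349} (2011), 623--645.

\end{thebibliography}
\end{document}
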